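\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{thm}{Theorem}
\renewcommand*{\thethm}{\Alph{thm}}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CC}{\mathcal{C}}
\DeclareMathOperator{\inte}{int}

\title{The degree of an immersed plane curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to an absolute constant factor, the least degree of a real nodal algebraic curve isotopic to a given generic immersed closed curve in the plane. This answers the extension of Hilbert's sixteenth problem to compact nodal curves at the level of orders of magnitude. The answer is a packing invariant of the dual graph. The main step is a coarsening theorem for plane curves in which no constant factor is lost from one scale to the next. As an application, a uniformly random curve with $n$ double points has an algebraic model of degree $O(\sqrt n)$, which is the least order allowed by the genus formula.
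\end{abstract}
\maketitle

\section{Introduction}

\subsection{The least degree of a nodal curve}
The first part of Hilbert's sixteenth problem asks which arrangements of ovals occur on a real plane curve of a given degree. Its extension to nodal curves asks the same about generic immersed curves, and contains the problem of the mutual position of several nonsingular curves. Complete answers are known only in low degree; see \cite{DK} for a survey and \cite{Maletto,Orevkov26} for recent work on unions of curves. The asymptotic study of the problem was begun by Orevkov and Kharlamov \cite{OK}, who estimated the number of isotopy types of nonsingular curves. One can also fix the picture and ask for the degree. Lerario and Stecconi \cite{LS} raised this question for smooth hypersurfaces and gave upper bounds in terms of the reach.

We call \emph{diagram} the image $D\subset\R^2$ of a generic immersion of a nonempty finite union of circles. Its double points are its \emph{nodes}, and the components of $\R^2\setminus D$ are its \emph{faces}. Let $\deg(D)$ be the least degree of a real projective plane curve, with no complex singularities other than nodes, whose real locus lies in $\R^2$ and is isotopic to $D$. If $D$ is connected and has $n\ge1$ nodes, then
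\begin{equation}\label{eq:classical}
\sqrt{2n}\le\deg(D)\le O(n).
\end{equation}
The first inequality is the bound on the number of nodes of a plane curve. The second comes from drawing $D$ in a grid and applying Brusotti's theorem. Both orders occur, and the problem is to locate $\deg(D)$ between them.

Define the \emph{distance} between two faces as the least number of times that a path joining them, and avoiding the nodes, crosses $D$. Let $N_D(\ell)$ be the largest number of faces at pairwise distance at least $\ell$, and set
\[
\nu(D):=\max_{\ell\ge1}\ \ell\,\sqrt{N_D(\ell)-1}.
\]
We show that this number gives the order of the degree for every diagram.

\begin{thm}\label{thm:A}
There is an absolute constant $c_1$ such that, for every diagram $D$,
\[
\tfrac1{320}\,\nu(D)\le\deg(D)\le c_1\,\nu(D).
\]
The upper bound is realized by an irreducible curve whose only complex singular points are the nodes of the diagram.
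\end{thm}

In particular, $\deg(D)$ can be approximated within a constant factor in polynomial time (Remark \ref{rem:algorithm}). Drawing in a grid cannot give the upper bound (Remark \ref{rem:grid}). Our constant $c_1$ is very large, and we do not treat curves that meet every real line.

\subsection{Cables}
A classical way to construct real curves, which goes back to Wiman (see \cite{Orevkov12}), is to perturb a union of nearby copies of a curve. Taking $k$ copies multiplies the degree by $k$. On diagrams it corresponds to the \emph{cable} $H^{k,L}$, in which each strand of $H$ is replaced by $k$ parallel strands, braided in a fixed pattern of length $L$ (Definition \ref{def:cable}). The upper bound in Theorem \ref{thm:A} rests on the following combinatorial statement.

\begin{thm}\label{thm:B}
There are absolute constants $k,L,c_2$, with $k$ even, such that for every connected diagram $D$ there are connected diagrams $D=D_0,D_1,\dots,D_J$ with the following properties:
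\begin{enumerate}
\item $D_J$ is a circle and $k^J\le c_2\,\nu(D)$;
\item $D_j$ is obtained by smoothing nodes of $D_{j+1}^{k,L}$;
\item $D_j$ has at most $c_2\,k^{2(J-j)}$ nodes.
\end{enumerate}
\end{thm}

The number $J$ of steps is unbounded, so the loss of a constant factor at each step would cost a power of $\nu(D)$. We avoid this loss by cutting the plane into nested cells. Across the cell boundaries the strands of a cable are used at full capacity. All the spare room is created inside the cells, anew at each scale. The cells are constructed with shortest path separators, a technique from planar graph algorithms \cite{LT,Frederickson,Thorup}.

\subsection{Random curves}
Connected diagrams with $n$ nodes are the $4$-regular planar maps with $n$ vertices. For a typical one, the lower bound in \eqref{eq:classical} has the correct order.

\begin{thm}\label{thm:C}
Let $D$ be a uniformly random rooted $4$-regular planar map with $n\ge1$ vertices, drawn with its root face unbounded. Then
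\[
2n\le\E\big[\deg(D)^2\big]\le c_3\,n
\]
for an absolute constant $c_3$.
\end{thm}

\section{Preliminaries}

\subsection{Diagrams and plane graphs}

\subsubsection{Smoothings and Tait graphs}
The \emph{edges} of a diagram are the components of the complement of its nodes. We color the faces black and white, so that adjacent faces have different colors and the unbounded face is white. Each node can be smoothed in two ways. A \emph{smoothing} of $H$ is any diagram obtained, up to isotopy, by smoothing some of the nodes of $H$.

\begin{lemma}\label{lem:connected}
Every diagram $D$ is a smoothing of a connected diagram $D^+$ with $\nu(D^+)=\nu(D)$.
\end{lemma}
\begin{proof}
If $D$ is disconnected, some face is adjacent to two different components. Join them by an arc in this face and contract the arc to a new node. The arc does not separate the face, so the faces and their adjacencies are unchanged. Repeat until the diagram is connected.
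\end{proof}

The \emph{Tait graph} $T(H)$ of a connected diagram $H$ has a vertex in each black face and an edge through each node. It is a connected plane graph, and it determines $H$ up to isotopy. The two smoothings of a node correspond to contracting and deleting its edge. A plane graph is a \emph{minor} of a plane graph $G$ if it is isotopic to one obtained from a subgraph of $G$ by contracting edges that are not loops.

\begin{lemma}\label{lem:minor}
Let $H,H'$ be connected diagrams. If $T(H')$ is a minor of $T(H)$, then $H'$ is a smoothing of $H$.
\end{lemma}
\begin{proof}
The vertices of $T(H')$ are represented by disjoint trees in $T(H)$. Since $T(H)$ is connected, these trees can be enlarged, keeping them disjoint, until they cover all vertices. Contract them, and delete the remaining edges that do not represent edges of $T(H')$. The corresponding smoothing of $H$ is connected and has Tait graph $T(H')$.
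\end{proof}

\subsubsection{Cables}
Given $k$ parallel strands, write $\sigma_u$ for a crossing of the strands in positions $u$ and $u+1$.

\begin{definition}\label{def:cable}
Let $k=2K$ and $L\ge1$. The \emph{cable} $H^{k,L}$ of a connected diagram $H$ is obtained as follows. Replace each strand by $k$ parallel strands, so that each node becomes a $k\times k$ array of nodes. Then insert along each edge the word
\[
(\omega\omega')^L\omega,\qquad \omega=\sigma_1\sigma_3\cdots\sigma_{k-1},\quad\omega'=\sigma_2\sigma_4\cdots\sigma_{k-2}.
\]
\end{definition}

A thin neighborhood of $H$ consists of a square for each node and a rectangle for each edge. We say that a piecewise linear plane graph $X$ \emph{runs along $H$ with load $K$} if it lies in this neighborhood and the following hold:
\begin{itemize}
\item each cross-section of each rectangle meets $X$ in at most $K$ points;
\item in each square $X$ consists of disjoint arcs, which either all join the same two opposite sides, or all start on one side and end on the two sides adjacent to it.
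\end{itemize}

\begin{lemma}\label{lem:routing}
For all $K,e$ there is $L$ with the following property. If $X$ runs along $H$ with load $K$, and has at most $e$ vertices and corners in each rectangle, then $X$ is a minor of $T(H^{2K,L})$.
\end{lemma}
\begin{proof}
Put $k=2K$. Since $k$ is even, the faces of the cable that come from faces of $H$ are white. Along an edge, the $K$ strips between the strands $2r-1$ and $2r$ are black. A letter $\sigma_{2r-1}$ cuts the $r$-th strip, and a letter $\sigma_{2r}$ joins it to the next one. So the rectangle contains a grid graph with $K$ rows and $L$ columns, with a pendant vertex at both ends of each row.

Sweep the rectangle by cross-sections, and assign the arcs of $X$ to distinct rows in their order. Any order-preserving change of this assignment can be made in $K^2$ columns. At a vertex or corner with $p$ arcs on its left and $q$ on its right, free a block of $\max(p,q,1)$ consecutive rows and represent the vertex by a vertical path across this block. Thus, if $L$ is large in terms of $K$ and $e$, the part of $X$ in the rectangle is a minor of the grid. Its ends can be placed in any prescribed rows that respect their order.

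In a square, index the faces by $(p,q)$ with $0\le p,q\le k$. The black ones are those with $p+q$ odd, and diagonal neighbors are adjacent in the Tait graph. The black faces on the sides of the square are the pendant vertices above; on the west side they are the $(0,q)$ with $q$ odd. The zigzags
\[
(0,q),(1,q+1),(2,q),\dots,(k,q)
\]
are $K$ disjoint paths from west to east. Suppose instead that $m'$ arcs go from west to south and $m''$ from west to north, where $m'+m''\le K$. Use the diagonals from $(0,q)$ to $(q,0)$ for the $m'$ smallest odd $q$, and those from $(0,q)$ to $(k-q,k)$ for the $m''$ largest. These are disjoint. Together with the paths in the rectangles they give the required minor.
\end{proof}

\subsubsection{Width}
Let $X$ be a graph in a closed disc, meeting the boundary only at some free ends of edges. Removing a boundary point that is not an end turns the disc into the half-plane $\{x\ge0\}$. A \emph{layout} is a piecewise linear drawing of $X$ obtained from such an orientation-preserving identification. We say that $X$ has \emph{width at most $w$} if, for every choice of the removed point, it has a layout that meets each vertical line in at most $w$ points.

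\begin{lemma}\label{lem:width}
Cut the disc into two discs along an arc transverse to $X$. If the two parts of $X$ have widths at most $w_1,w_2$ and have $m_1,m_2$ ends, then $X$ has width at most $\max(w_1,w_2)+3(m_1+m_2)$.
\end{lemma}
\begin{proof}
For both parts, remove the same endpoint of the arc. The ends on the arc are then the highest in one layout, say the first, and the lowest in the other. Place the second layout to the right of the first, and prolong its ends to the left above the first. Join the ends on the arc in pairs by nested caps. This layout of $X$ meets vertical lines in at most $\max(w_1+m_2,w_2)$ points. To change the removed point, lead some of the ends around the right of the picture. This adds at most $2(m_1+m_2)$ points.
\end{proof}

\subsubsection{Separators}
We use the following result of Lipton and Tarjan \cite[Lemma 2 and its proof]{LT}.

\begin{theorem}\label{thm:LT}
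Consider a triangulation of the sphere, a spanning tree, and nonnegative weights on the vertices. Some edge outside the tree closes, with the tree, a cycle such that each of the two open discs it bounds carries at most $2/3$ of the total weight.
\end{theorem}

\subsection{Real algebraic geometry}

\subsubsection{Classical results}
The first result is due to Brusotti \cite{Brusotti}; see also \cite{BR}.

\begin{theorem}[Brusotti]\label{thm:brusotti}
Let $C=\{P=0\}$ be a real plane projective curve of degree $d$, possibly reducible, whose only singularities are nodes. The nodes impose independent conditions on the forms of degree $d$, and:
\begin{enumerate}
\item the real forms near $P$ for which all the nodes persist make up an analytic manifold, whose tangent space at $P$ consists of the real forms vanishing at the nodes;
\item any conjugation-invariant set of nodes can be smoothed, with a prescribed smoothing at each real one, by an arbitrarily small real perturbation of $P$ that keeps the other nodes.
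\end{enumerate}
\end{theorem}

In (2), the new curve is irreducible if the smoothed nodes connect all the irreducible components of $C$. An oval is \emph{nonempty} if it surrounds another oval. For the next two bounds see \cite{Arnold,Viro}.

\begin{theorem}[Harnack, Arnold]\label{thm:arnold}
A nonsingular real plane curve of degree $d\ge2$ has at most $\frac12(d-1)(d-2)+1\le d^2/2$ ovals. If $d=2m$, at most $(m-1)(m-2)+1\le m^2$ of them are nonempty.
\end{theorem}

\subsubsection{Algebraic cables}
We say that a diagram is \emph{realized in degree $d$} if it is isotopic to the real locus, contained in $\R^2$, of an irreducible real nodal curve of degree $d$ all of whose nodes are real. By Theorem \ref{thm:brusotti}, its smoothings are then realized in degree $d$ as well.

\begin{prop}\label{prop:cable}
For even $k$ and any $L$ there is $c(k,L)$ with the following property. If a connected diagram $H$ with $n$ nodes is realized in degree $d$, and $d^2\ge c(k,L)(n+1)$, then $H^{k,L}$ is realized in degree $kd$.
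\end{prop}
\begin{proof}
Let $C=\{P=0\}$ realize $H$. Its normalization has genus $g=\frac12(d-1)(d-2)-n$, and is immersed in the plane with a normal bundle of degree $d^2-2n=2g-2+3d$. This bundle is base point free, and its space of sections has dimension $\frac12d(d+3)-n$. The forms of degree $d$ vanishing at the nodes, taken modulo $P$, inject into this space and have the same dimension. By Theorem \ref{thm:brusotti}(1), every real section $s$ is therefore the velocity of a family $C(s,\epsilon)$ of real irreducible curves with $n$ nodes. In local holomorphic coordinates where a branch of $C$ is $y=0$, the corresponding branch of $C(s,\epsilon)$ is
\begin{equation}\label{eq:branch}
y=\epsilon s(x)+O(\epsilon^2).
\end{equation}

Let $\sigma_{u_1}\cdots\sigma_{u_w}$ be the word of Definition \ref{def:cable}, followed by a word in which every two strands cross. We choose $w+1$ points along each of the at most $2n+1$ edges of the real locus. If $c(k,L)$ is large, their number does not exceed the dimension of the space of sections. A nonzero section has finitely many zeros, so we can choose the points one at a time in such a way that evaluation at all of them is surjective.

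Hence there are real sections $s_1,\dots,s_k$ with the following property: along each edge, their order changes by the transposition $(u_i,u_i+1)$ from the $i$-th point to the next. This is an open condition. By Bertini's theorem we may also assume that the differences $s_r-s_{r'}$ have simple zeros, none of them over a node, and that no three of the sections agree at any point.

By \eqref{eq:branch}, for small $\epsilon>0$ the union of the curves $C(s_r,\epsilon)$ is a real nodal curve of degree $kd$. Its real locus has a $k\times k$ array of nodes near each node of $C$, and follows some word in the $\sigma_u$ along each edge. Between the $i$-th point and the next, the set of the $u_i$ lowest strands changes, so the letter $\sigma_{u_i}$ occurs there.

Keep the arrays, and one such occurrence for each letter of the word of Definition \ref{def:cable}. Smooth the other real nodes so that the strands remain parallel, and smooth all nonreal nodes. The real locus becomes $H^{k,L}$. The additional word ensures that a node has been smoothed between any two of the $k$ components, so the new curve is irreducible.
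\end{proof}

\subsubsection{Nested ovals}
A \emph{chain of length $R$} is a sequence of $R$ ovals in which each oval after the first is the smallest one surrounding the previous one. The next proof combines Arnold's inequality with the use of the Borsuk--Ulam theorem familiar from the polynomial ham sandwich theorem \cite{ST}.

\begin{lemma}\label{lem:chains}
Let $C$ be a nonsingular real curve of degree $d$ whose real locus lies in $\R^2$. If it has $q$ chains of length $R$ with no oval in common, then $q\le6400\,d^2/R^2$.
\end{lemma}
\begin{proof}
Harnack's bound gives $qR\le d^2/2$, which suffices if $R<20$. Assume $R\ge20$ and $q\ge1$, and put
\[
h=\lfloor R/4\rfloor\ge R/5,\qquad m=\lfloor\sqrt q\rfloor,\qquad g=\lceil m^2/2\rceil\le q.
\]
Then $2m<d$. Take $g$ of the chains, and in each of them four disjoint \emph{groups} of $h$ consecutive ovals.

Since $C$ is irreducible, a nonzero polynomial $Q$ of degree at most $2m$ does not vanish identically on any oval. For each group $B$, the function
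\[
\psi_B(Q)=\sum_{o\in B}\frac{\int_oQ}{\int_o|Q|}
\]
is thus continuous and odd on the unit sphere of such polynomials. This sphere has dimension $2m^2+3m\ge4g$, so all the $\psi_B$ vanish at some $Q$.

Call a group \emph{cut} if at least half of its ovals meet $\{Q=0\}$, and let $\gamma$ be the number of cut groups. B\'ezout's theorem gives
\begin{equation}\label{eq:cut}
\gamma h/2\le2md.
\end{equation}
If $B$ is not cut, the equation $\psi_B(Q)=0$ forces $Q$ to be positive on one oval of $B$ and negative on another. Perturb $Q$ so that it defines a nonsingular curve of degree $2m$, keeping these signs. This curve has an oval $\omega_B$ that separates the two ovals.

The ovals $\omega_B$ are distinct. Indeed, suppose $\omega_B=\omega_{B'}$ with $B\ne B'$. The outermost ovals $O$ of $B$ and $O'$ of $B'$ both surround this oval, so we may assume that $O'$ lies inside $O$. Since $O'$ also surrounds the innermost oval of $B$, it belongs to $B$, a contradiction.

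The ovals $\omega_B$ coming from one chain are nested, so all but one of them are nonempty. Arnold's inequality gives $3g-\gamma\le m^2$, whence $\gamma\ge m^2/2$. By \eqref{eq:cut}, $m\le8d/h\le40d/R$. Finally $q\le4m^2$.
\end{proof}

\section{Coarsening a diagram}

Throughout this section $D$ is a connected diagram, $\nu=\nu(D)\ge1$, and $\Phi_*$ is a closed disc containing $D$ in its interior.

\subsection{Cell decompositions}
Mark a point in each bounded face. For $t\ge0$, choose a maximal set of faces that contains the unbounded face and has pairwise distances at least $2^t$. Let $Z_t$ be the set of marked points in these faces. Then $|Z_t|\le\nu^24^{-t}$, and $Z_0$ consists of all the marked points. For a closed disc $\Phi$ define
\[
m_t(\Phi):=\sum_{s=0}^t8^{s-t}\,|Z_s\cap\inte\Phi|.
\]
The weights are chosen so that the following two bounds hold together:
\begin{equation}\label{eq:mass}
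m_t(\Phi_*)\le2\nu^24^{-t},\qquad m_t(\Phi)\le8\,m_{t+1}(\Phi).
\end{equation}

\begin{definition}
A \emph{segment of scale $t$} is an arc with endpoints in white faces that avoids the nodes and crosses $D$ transversally at most $2^{t+1}$ times. A \emph{decomposition of scale $t$} is a subdivision of $\Phi_*$ into closed discs, called \emph{cells}, together with a finite family of disjoint segments of scale $t$. Each segment is required to lie on the common boundary of two cells, and the rest of the cell boundaries to lie in white faces. The arcs of the boundary of a cell complementary to its segments are its \emph{gates}.
\end{definition}

We use two operations. To \emph{halve} a segment of scale $t+1$ is to remove a short subarc in a white face, leaving two segments of scale $t$. This is always possible: a segment with $c$ crossings has $c$ even, and we cut after $\min(c,2^{t+1})$ of them. To \emph{split} a cell of scale $t$ is to cut it in two along a simple arc that has its endpoints in gates and carries exactly five new segments of scale $t$. Any simple arc between gates with at most $5\cdot2^{t+1}$ crossings will do, since segments are allowed to miss $D$.

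\begin{lemma}\label{lem:split}
Let $\Phi$ be a cell of scale $t$ with $p$ segments. Suppose that every point of $\Phi\setminus D$ is joined to $\partial\Phi$ by a path with fewer than $2^{t+1}$ crossings.
\begin{enumerate}
\item If $m_t(\Phi)>0$, then $\Phi$ can be split so that both parts have $m_t\le\frac23m_t(\Phi)$.
\item If $p\ge7$, then $\Phi$ can be split so that each part receives at most $\frac23p+1$ of the old segments.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a triangulation of $\Phi$, transverse to $D$, whose vertices include the marked points in $\Phi$ and a point of each gate. We require that each edge cross $D$ at most twice, and that the least number of crossings from each vertex to $\partial\Phi$ be attained along edges. (Refine the dual graph of $D\cap\Phi$.) Add an apex joined to all boundary vertices, obtaining a triangulated sphere. Take the spanning tree formed by the edges at the apex and by a forest of paths to $\partial\Phi$ with the fewest crossings.

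For (1), give the interior marked points their weights in $m_t$. For (2), give weight one to a vertex in each of the $p$ gates. Apply Theorem \ref{thm:LT}. In neither case can the cycle be a triangle at the apex with an edge in $\partial\Phi$, since too much weight would lie on its other side.

If the cycle passes through the apex, its part in $\Phi$ is a simple arc between two boundary points. Otherwise we are in case (1), because at least $p-1$ of the gate vertices lie on the side of the apex. The cycle is then joined to $\partial\Phi$ by a path of the forest, possibly trivial. Doubling this path opens the cycle into a simple arc between two nearby boundary points, which has the same bound on the weight of either side.

In all cases the arc follows two paths of the forest and one further edge, so it has at most $2\cdot2^{t+1}$ crossings. Within a thin collar of $\partial\Phi$, slide each endpoint that is not in a gate in the positive direction until it reaches one. This adds at most $2\cdot2^{t+1}$ crossings and puts no further marked point in the interior of either side. In case (2), a boundary arc containing at most $\frac23p$ gate vertices becomes an arc containing at most $\frac23p+1$ segments.
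\end{proof}

\begin{prop}\label{prop:hierarchy}
There are decompositions $\CC_t$ of scale $t$, for $t\ge0$, such that:
\begin{enumerate}
\item if $2^t>2\nu$, then $\CC_t$ has the single cell $\Phi_*$ and no segments;
\item $\CC_t$ is obtained from $\CC_{t+1}$ by halving all segments and then making at most $100$ successive splittings in each cell, and every disc occurring in this process has at most $270$ segments;
\item every cell of $\CC_t$ has at most $120$ segments and satisfies $m_t<1$;
\item $\CC_t$ has at most $\max(1,5040\,\nu^24^{-t})$ cells.
\end{enumerate}
\end{prop}
\begin{proof}
If $2^t>2\nu$, define $\CC_t$ by (1); then (3) follows from \eqref{eq:mass}. We continue by descending induction. Let $\Phi$ be a cell of $\CC_{t+1}$. Since $m_{t+1}(\Phi)<1$, its interior contains no point of $Z_{t+1}$. By maximality, every face is at distance less than $2^{t+1}$ from the unbounded face or from a face containing such a point. Hence the hypothesis of Lemma \ref{lem:split} holds for $\Phi$ and for all its subdiscs. After halving, $\Phi$ has at most $240$ segments, and $m_t(\Phi)<8$.

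First apply Lemma \ref{lem:split}(1) as long as some piece has $m_t\ge1$. Since $8(2/3)^6<1$, the depth of this process is at most $6$. It makes at most $63$ splittings, and none if $m_t(\Phi)<1$. Each piece has at most $240+30$ segments. Summed over the pieces, the number of segments is at most $240+630=870$.

Next apply Lemma \ref{lem:split}(2) as long as some piece has more than $120$ segments. When a piece with $p>120$ segments is split, each part has fewer than $p$ segments and at least $p/3+4>40$. If this piece ends up in $q$ parts, then $p+10(q-1)\ge40q$, so $q\le p/30$. Thus this phase makes at most $870/30=29$ splittings in $\Phi$, and multiplies the total number of segments of the pieces by at most $4/3$. This proves (2) and (3).

Let $P_t$ be the sum, over the cells of $\CC_t$, of their numbers of segments. By \eqref{eq:mass}, the first phase makes at most $126\nu^24^{-t}$ splittings in all cells together. Therefore
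\[
P_t\le\tfrac43\big(2P_{t+1}+1260\,\nu^24^{-t}\big),
\]
and by induction $P_t\le5040\,\nu^24^{-t}$. If there is more than one cell, each has a segment. This proves (4).
\end{proof}

\subsection{Coarse diagrams}
For each $j\ge20$ we construct a diagram $H_j$, using only the decompositions $\CC_j$ and $\CC_{j-20}$. Call the cells of $\CC_{j-20}$ \emph{blocks}. If there is only one block, let $Y_j$ be an arc in $\inte\Phi_*$ and let $H_j$ be a circle in $\inte\Phi_*$ containing it. Otherwise we proceed in three steps.

\emph{Step 1.} In each block draw a plane binary tree whose leaves are the midpoints of the segments of the block. Give the tree a root edge that ends freely in the interior, and call it the \emph{stub} of the block. The trees meet at the midpoints, and their union is connected, because every splitting arc carries a segment.

\emph{Step 2.} Each half of a segment of $\CC_j$ is now crossed by $2^{19}$ parallel edges. In a thin neighborhood of this half, replace them by a single edge that crosses it and branches by a binary tree on either side. Call the resulting connected plane graph $Y_j$. It crosses each segment of $\CC_j$ exactly twice, and its vertices have valence one or three. At a trivalent vertex we call \emph{trunk} the edge that leads towards the root of the binary tree containing it.

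\emph{Step 3.} Each cell of $\CC_j$ contains an even number of vertices of $Y_j$, because an even number of edges leave it. Join these vertices in pairs by arcs in the interior of the cell, in general position with respect to $Y_j$ and to each other. At a trivalent vertex the arc arrives opposite to the trunk, and at a free end it prolongs the stub. The union of $Y_j$ and these arcs is a connected diagram $H_j$.

A cell of $\CC_j$ contains at most $101^{20}$ blocks. So there are only finitely many possibilities for the part of $Y_j$ in a cell, up to homeomorphism, and we fix a choice of arcs for each of them. Finally, set $H_0:=D$.

\begin{lemma}\label{lem:adapted}
There is an absolute constant $\mu$ such that, for $j=0$ and for all $j\ge20$, the diagram $H_j$ has at most $\mu$ nodes in each cell of $\CC_j$. It crosses each segment of $\CC_j$ twice or not at all, and the gates of $\CC_j$ lie in its white faces.
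\end{lemma}
\begin{proof}
For $j\ge20$ the first two claims hold by construction. The gates are white because the union of the cell boundaries is connected, contains $\partial\Phi_*$, and is crossed only on the segments, an even number of times on each.

For $j=0$ only the bound on the nodes needs proof. A cell $\Phi$ of $\CC_0$ has no marked point in its interior, so $D\cap\Phi$ contains no cycle. It is thus a forest with at most $240$ leaves, and has fewer than $120$ nodes.
\end{proof}

\subsection{Proof of Theorem B}
We recall the statement.

\begin{thmB}
There are absolute constants $k,L,c_2$, with $k$ even, such that for every connected diagram $D$ there are connected diagrams $D=D_0,D_1,\dots,D_J$ with the following properties:
\begin{enumerate}
\item $D_J$ is a circle and $k^J\le c_2\,\nu(D)$;
\item $D_j$ is obtained by smoothing nodes of $D_{j+1}^{k,L}$;
\item $D_j$ has at most $c_2\,k^{2(J-j)}$ nodes.
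\end{enumerate}
\end{thmB}

\begin{proof}
Let $i=0$ or $i\ge20$. The segments of $\CC_i$ cut the black faces of $H_i$ into discs. Let $X_i$ be the plane graph with a vertex in each of these discs, an edge through each node of $H_i$, and an edge across each black subarc of a segment. Contracting the edges of the last kind gives $T(H_i)$. By Lemma \ref{lem:adapted}, $X_i$ avoids the gates of $\CC_i$ and crosses each of its segments at most once.

\emph{The width of a cell.} The part of $X_i$ in a cell of $\CC_i$ has bounded size. Its width is therefore at most an absolute constant $w_0$. For $t>i$, a cell of $\CC_t$ is reassembled from cells of $\CC_{t-1}$ by at most $100$ gluings. Each disc involved has at most $270$ segments of scale $t-1$, hence at most $270\cdot2^{t-1-i}$ ends. By Lemma \ref{lem:width}, passing from scale $t-1$ to scale $t$ increases the width by at most $81000\cdot2^{t-i}$. Summing, the part of $X_i$ in a cell of $\CC_t$ has width at most
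\begin{equation}\label{eq:width}
w_0+2^{18}\cdot2^{t-i}.
\end{equation}

Fix an integer $a>20$ with $w_0\le2^{a-2}$, and put $k=2^a$ and $K=2^{a-1}$. This choice is not circular, since $\mu$ and $w_0$ were defined without reference to $a$.

\emph{One step.} We claim that, after an isotopy, $X_i$ runs along $H_{i+a}$ with load $K$. The blocks used to construct $H_{i+a}$ are the cells of scale $i+a-20$. By \eqref{eq:width}, the part of $X_i$ in a block has width at most $2^{a-2}+2^{a-2}=K$. Move it into a thin rectangle along the stub, near the free end, and let its ends run in parallel along the tree of Step 1 to the segments of the block. Each such segment is crossed at most $2^{a-20}$ times, so each edge of this tree carries at most $120\cdot2^{a-20}\le K$ strands. (If there is only one block, all of $X_i$ is placed along the arc $Y_{i+a}$.)

Near each half of a segment of $\CC_{i+a}$, gather the strands along the trees of Step 2. This half consists of $2^{a-1}=K$ segments of scale $i$, so each edge again carries at most $K$ strands.

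At a trivalent vertex of $Y_{i+a}$, all strands pass from the trunk to the two sides adjacent to it. Where an arc of Step 3 crosses $Y_{i+a}$, they go straight through. No strand passes through the remaining nodes. This proves the claim.

The part of $X_i$ in a block has size bounded in terms of $a$, so the layouts can be chosen from a fixed finite list. Each edge of $H_{i+a}$ contains at most two of them. By Lemma \ref{lem:routing}, there is an absolute constant $L$ such that $X_i$, and hence $T(H_i)$, is a minor of $T(H_{i+a}^{k,L})$. By Lemma \ref{lem:minor}, $H_i$ is a smoothing of $H_{i+a}^{k,L}$.

\emph{Conclusion.} Let $J$ be the least integer with $2^{aJ-20}>2\nu$, and set $D_j:=H_{aj}$. Then (2) holds, $D_J$ is a circle by Proposition \ref{prop:hierarchy}(1), and $\nu\le k^J\le2^{a+21}\nu$. By Lemma \ref{lem:adapted} and Proposition \ref{prop:hierarchy}(4), the number of nodes of $D_j$ is at most
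\[
\mu\max\big(1,5040\,\nu^2k^{-2j}\big)\le5040\,\mu\,k^{2(J-j)}.\qedhere
\]
\end{proof}

\section{The least degree}

\subsection{Proof of Theorem A}
We recall the statement.

\begin{thmA}
There is an absolute constant $c_1$ such that, for every diagram $D$,
\[
\tfrac1{320}\,\nu(D)\le\deg(D)\le c_1\,\nu(D).
\]
The upper bound is realized by an irreducible curve whose only complex singular points are the nodes of the diagram.
\end{thmA}

\begin{proof}
\emph{Upper bound.} By Lemma \ref{lem:connected} we may assume that $D$ is connected. Take the diagrams $D_j$ of Theorem \ref{thm:B}. Fix an even integer $d_*$ with $d_*^2\ge c(k,L)(c_2+1)$, and put $d_j=d_*k^{J-j}$. The circle $D_J$ is realized in degree $d_*$ by $x^{d_*}+y^{d_*}=1$.

Suppose that $D_{j+1}$ is realized in degree $d_{j+1}$. By Theorem \ref{thm:B}(3) it satisfies the hypothesis of Proposition \ref{prop:cable}. So its cable, and hence the smoothing $D_j$ of that cable, is realized in degree $kd_{j+1}=d_j$. By descending induction, $D$ is realized in degree $d_*k^J\le d_*c_2\,\nu(D)$.

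\emph{Lower bound.} Let $D$ be the real locus of a nodal curve of degree $d$. By Theorem \ref{thm:brusotti}, any smoothing of all the nodes of $D$ is the real locus of a nonsingular curve of degree $d$. Smoothing so as to keep the faces of one color apart, Harnack's bound shows that there are at most $d^2/2$ bounded faces of that color. Hence $N_D(\ell)-1\le d^2$ for all $\ell$, which is enough for $\ell\le2$.

Let $\ell\ge3$, and put $R=\lceil\ell/2\rceil-1\ge\ell/4$, so that $2R<\ell$. Let $x_1,\dots,x_N$ be faces at pairwise distance at least $\ell$. The distances of two adjacent faces from $x_i$ differ by exactly one, because their colors differ. For $0\le r<R$, let $E_{i,r}$ be the set of edges that separate faces at distances $r$ and $r+1$ from $x_i$. Since $2R<\ell$, no edge and no node is involved for two different values of $i$.

Around a node, the distances from $x_i$ form one of the cyclic patterns $(s,s+1,s,s+1)$ and $(s,s+1,s+2,s+1)$. In both cases some smoothing joins only edges lying between the same two distances. Use it at every node on an edge of some $E_{i,r}$, and smooth the other nodes arbitrarily. Each $E_{i,r}$ then becomes a union of ovals.

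All the $x_i$, with at most one exception, are at distance at least $R$ from the unbounded face. For such an $x_i$, a shortest path to the unbounded face crosses each $E_{i,r}$ exactly once, and these are its first $R$ crossings. The ovals that it crosses there surround $x_i$ and form a chain of length $R$. We obtain $N-1$ chains with no oval in common, and Lemma \ref{lem:chains} gives
\[
N-1\le6400\,d^2/R^2\le(320\,d/\ell)^2.\qedhere
\]
\end{proof}

\subsection{Consequences}
The following bound is an algebraic counterpart of the area estimate of Dolev, Leighton and Trickey \cite{DLT} for drawings of planar graphs in a grid.

\begin{corollary}
If $D$ has $F$ faces, and the distance between any two of them is at most $\Delta$, then $\deg(D)\le c_1\sqrt{2F\Delta}$.
\end{corollary}
\begin{proof}
If $N_D(\ell)\ge2$, then $\ell\le\Delta$. The open balls of radius $\ell/2$ around faces at pairwise distance at least $\ell$ are disjoint, and each contains at least $\ell/2$ faces. Hence $\ell^2N_D(\ell)\le2\ell F\le2\Delta F$.
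\end{proof}

This order is attained by single immersed circles. Take $q\ge2$ families of $h$ concentric circles, side by side, and connect them as in Lemma \ref{lem:connected}. Then $F=qh+1$, $\Delta=2h$ and $\nu\ge2h\sqrt{q-1}$.

\begin{remark}\label{rem:algorithm}
Let $N_t$ be the size of any maximal set of faces at pairwise distance at least $2^t$. Such a set can be found greedily, and $N_D(2^{t+1})\le N_t\le N_D(2^t)$. Thus $\max_t2^t\sqrt{N_t-1}$ lies between $\nu(D)/4$ and $\nu(D)$, and is computable in polynomial time.
\end{remark}

\begin{remark}\label{rem:grid}
For each $0\le j\le S$ take $4^{S-j}$ families of $2^j$ concentric circles, all side by side, and connect them as in Lemma \ref{lem:connected}. Summing over the families with $2^j\ge\ell/2$ gives $N_D(\ell)-1\le12\cdot4^S/\ell^2$, so $\deg(D)=O(2^S)$. On the other hand, in a smoothing of a square grid, $h$ nested ovals enclose at least a constant times $h^2$ squares. A grid in which $D$ can be drawn therefore has side at least of order $\sqrt S\,2^S$.
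\end{remark}

\subsection{Proof of Theorem C}
We recall the statement.

\begin{thmC}
Let $D$ be a uniformly random rooted $4$-regular planar map with $n\ge1$ vertices, drawn with its root face unbounded. Then
\[
2n\le\E\big[\deg(D)^2\big]\le c_3\,n
\]
for an absolute constant $c_3$.
\end{thmC}

\begin{proof}
The lower bound follows from \eqref{eq:classical}. The dual of $D$ is a uniform rooted quadrangulation with $n$ faces, and the distance between faces of $D$ is its graph distance. We use the Cori--Vauquelin--Schaeffer encoding; see \cite[Sections 4 and 5]{LGM}. It provides a sequence of vertices $u_0,\dots,u_{2n}$, which visits all vertices of the quadrangulation but one, and integer labels $V_0,\dots,V_{2n}$. For $i\le j$ they satisfy
\[
\operatorname{dist}(u_i,u_j)\le V_i+V_j-2\min_{i\le r\le j}V_r+2,\qquad\E|V_i-V_j|^{12}\le C|i-j|^3.
\]
Here and below, $C$ denotes an absolute constant. By Kolmogorov's chaining argument, the oscillation of $V$ on an interval of length $s$ has twelfth moment at most $Cs^3$.

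Let $\ell\ge10$. Cover $[0,2n]$ by $\lceil2n/\ell^3\rceil$ intervals with integer endpoints and length at most $s=\min(\ell^3,2n)$. Call an interval \emph{bad} if the oscillation of $V$ on it exceeds $\ell/4$. This has probability at most $Cs^3\ell^{-12}\le C\ell^{-3}$.

Assign each vertex to an interval in which it is visited. Assign the unvisited vertex to the interval of one of its neighbors. An interval receives at most $s+2$ vertices. If it is not bad, their mutual distances are at most $\ell/2+3<\ell$. Therefore
\[
\E\big[N_D(\ell)-1\big]\le\frac{2n}{\ell^3}+(s+1)\Big\lceil\frac{2n}{\ell^3}\Big\rceil\frac C{\ell^3}\le\frac{Cn}{\ell^3}.
\]
The last bound also holds for $\ell<10$, because $D$ has $n+2$ faces. Hence
\[
\E\big[\nu(D)^2\big]\le\sum_{t\ge0}4^{t+1}\,\E\big[N_D(2^t)-1\big]\le Cn,
\]
and Theorem \ref{thm:A} gives the result.
\end{proof}

\end{document}
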